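\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\bD{\mathbb{D}}
\def\bR{\mathbb{R}}
\def\Leb{{\rm Leb}}
\def\e{\varepsilon}

\begin{document}

\title{Polarity of points for non-linear systems \\ of stochastic wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider a system of $m$ non-linear stochastic wave equations in spatial dimension $d\leq 3$, with smooth and uniformly elliptic coefficients. The noise is Gaussian, white in time, and has a Riesz covariance of exponent $\beta$ in space. We prove that the solution hits a given point with positive probability if and only if $m<2(d+1)/(2-\beta)$. This settles all the dimensions left open by Dalang and Sanz-Sol\'e, including the critical one. We also bound the probability of hitting a set, from below by a capacity and from above by a Hausdorff measure, with the same index as for the linear system. The critical case rests on a description of the tangent field of the solution, which we derive from the maximum principle for spectral measures of Balan and Song.
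\end{abstract}

\section{Introduction}

The subject of this article is the following system of equations for an $\bR^m$-valued random field $u$:
\begin{equation}
\left\{\begin{array}{rcl}
\displaystyle \frac{\partial^2 u}{\partial t^2}(t,x) & = & \Delta u(t,x)+\sigma(u(t,x))\dot{W}(t,x)+b(u(t,x)), \quad t>0,\ x \in \bR^d, \\[2ex]
u(0,x) & = & \displaystyle \frac{\partial u}{\partial t}(0,x)\ =\ 0, \quad x \in \bR^d.
\end{array}\right. \label{wave}
\end{equation}
Here $d\in\{1,2,3\}$. The $m$ components of $\dot W$ are independent Gaussian noises, white in time, with spatial covariance $f(x)=|x|^{-\beta}$, where $0<\beta<2\wedge d$. The coefficients are smooth and $\sigma$ is uniformly elliptic (see Hypothesis A below). A point $a\in\bR^m$ is called {\em polar} if, almost surely, $u(t,x)\neq a$ for all $t>0$ and $x\in\bR^d$. We ask for which values of $m$ points are polar.

For non-linear systems of heat equations, this question has a substantial literature. Bounds on hitting probabilities with an arbitrarily small loss in the index were obtained in \cite{DKN09}. The loss was removed from the lower bound in \cite{DP21}, and from the upper bound in \cite{DNP25}. In the critical dimension, almost all points were shown to be polar in \cite{DMX21}. That proof uses local linearization: near a space-time point $z$, the increments of $u$ are close to those of the linear solution multiplied by $\sigma(u(z))$.

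Less is known for waves. Hyperbolic systems driven by a two-parameter white noise were treated in \cite{DN04}, by methods specific to that noise. For the Riesz covariance, the relevant exponents are
$$\alpha=\frac{2-\beta}{2} \quad \mbox{and} \quad Q=\frac{d+1}{\alpha}=\frac{2(d+1)}{2-\beta}.$$
For the {\em linear} system, Dalang and Sanz-Sol\'e \cite{DSS10} proved that
\begin{equation}
\label{main-bounds}
c\,{\rm Cap}_{m-Q}(A)\leq P\big(u(U)\cap A\neq\emptyset\big)\leq C\,{\sf H}_{m-Q}(A),
\end{equation}
where $U$ is a space-time box and $A$ is a Borel subset of a fixed compact set. The critical dimension $m=Q$ was studied in \cite{DMX17}, again for linear systems. The non-linear system \eqref{wave} is the subject of the memoir \cite{DSS15}. There, the upper bound is proved with index $m-Q-\e$, and the lower bound with index $m-Q+4m^2/(2-\beta)+\e$. Hence points are polar for $m>Q$ and non-polar for small $m$, and the memoir leaves the interval in between as an open question. For example, if $d=3$ and $\beta=1$, this interval is $2\leq m\leq 8$. To our knowledge, these bounds have not been improved since.

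Our goal is to answer this question. We prove that {\em \eqref{main-bounds} holds for the non-linear system} (Theorem \ref{th-hitting}), and that {\em points are polar if and only if $m\geq Q$} (Theorem \ref{th-polar}). The second statement concerns every point, not only almost every point. We also obtain the corresponding results when $t$ or $x$ is fixed. As in \cite{DSS10}, the upper bound involves a Hausdorff measure, and we do not claim an upper bound by capacity.

The main obstacle is that local linearization fails for waves, as was shown in \cite{HOO24} for $d=1$ and white noise. An increment of $u$ near $z$ depends on $\sigma(u)$ along the whole backward light cone. We replace linearization using the key observation of Balan and Song \cite{BS17}: since $f\geq 0$, the spectral integrals associated with the wave kernel can be bounded uniformly over all shifts of the frequency, by an unshifted integral. (Related estimates appear in \cite{DM03,CD08}.) In \cite{BS17}, the shift is the sum of the preceding frequencies in a Wiener chaos kernel. Here it is the frequency of the random coefficient $\sigma(u)$. The uniform bound allows us to pass to the small-scale limit one frequency at a time. We find that the rescaled increments of $u$ converge to a conditionally Gaussian field, whose covariance is obtained by integrating $\sigma\sigma^T(u)$ along light rays (Theorem \ref{th-tangent}). When $m=Q$, the range of this field has measure zero, and we deduce from this that points are polar.

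The plan is the following. Section \ref{sec-prelim} describes the framework and the maximum principle. Section \ref{sec-incr} gives increment estimates with the exact exponent $\alpha$. In Section \ref{sec-dens}, we study the one-point and two-point densities, and in Section \ref{sec-hit} we prove \eqref{main-bounds}. The tangent field is identified in Section \ref{sec-tangent}, and the critical dimension is treated in Section \ref{sec-polar}. The appendix states the results that we quote from Malliavin calculus.

We close with some notation. We write $z=(t,x)$, $z'=(t',x')$ and $\cF\nu(\xi)=\int e^{-i\xi\cdot y}\nu(dy)$. For a random variable $Y$ with values in a Hilbert space, $\|Y\|_p=(E|Y|^p)^{1/p}$, where always $p\geq 2$. We let $\kappa_\gamma(r)$ be $r^{-\gamma}$ if $\gamma>0$, $1+\log_+(1/r)$ if $\gamma=0$, and $1$ if $\gamma<0$. The capacity ${\rm Cap}_\gamma(A)$ is the reciprocal of the infimum of $\iint\kappa_\gamma(|a-a'|)\nu(da)\nu(da')$ over the probability measures $\nu$ with compact support in $A$. We denote by ${\sf H}_\gamma$ the $\gamma$-dimensional Hausdorff measure, with ${\sf H}_\gamma=\infty$ if $\gamma<0$. Time is restricted to a bounded interval $[0,T]$, on which constants may depend.

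\section{Preliminaries}
\label{sec-prelim}

In this section, we define the solution and collect the estimates that we need for the wave kernel.

Let $\mu(d\xi)=c_\beta|\xi|^{\beta-d}d\xi$ be the spectral measure of $f$. Let $\cH_0$ be the completion of $C_c^\infty(\bR^d)$ for the norm given by
$$\|\nu\|_0^2=\iint f(y-y')\nu(dy)\nu(dy')=\int_{\bR^d}|\cF\nu(\xi)|^2\mu(d\xi).$$
A finite signed measure $\nu$ with $\iint f(y-y')|\nu|(dy)|\nu|(dy')<\infty$ belongs to $\cH_0$, and both formulas apply to it. The noise $W$ is an isonormal process over $\cH=L^2(\bR_+;\cH_0^m)$. We use the completed $\sigma$-field and filtration that it generates.

\vspace{3mm}

{\bf Hypothesis A.} The functions $\sigma:\bR^m\to\bR^{m\times m}$ and $b:\bR^m\to\bR^m$ are $C^\infty$, and their derivatives of order at least one are bounded. There exists $\rho>0$ such that $|\sigma(a)^Tv|\geq\rho|v|$ for all $a,v\in\bR^m$.

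\vspace{3mm}

This hypothesis is in force throughout. Since $d\leq 3$, the fundamental solution $G(r,dy)$ of the wave equation is a non-negative measure. It equals $r$ times the law of $r\Theta$, where $\Theta$ is a symmetric random vector with $|\Theta|\leq 1$, and $\cF G(r,\cdot)(\xi)=\sin(r|\xi|)/|\xi|$. For $s\geq 0$ and $r=(t-s)_+$, we let $G_z(s)$ be $r$ times the law of $x+r\Theta$, and we set
$$K_{z,z'}(s)=G_{z'}(s)-G_z(s).$$
By scaling, $\|G_z(s)\|_0=c\,r^\alpha$.

If $Z$ is a random field on $\bR^d$ with values in a Hilbert space, we denote by $\cN_p(Z\nu)$ the $L^p(\Omega)$-norm of $\|Z\nu\|_0$. Since $f$ and $G$ are non-negative,
\begin{equation}
\label{G-bound}
\cN_p(ZG_z(s))\leq Cr^\alpha\sup_{|y-x|\leq r}\|Z(y)\|_p.
\end{equation}
For a predictable field $Z(s,y)$, and $K=G_z$ or $K=K_{z,z'}$, we write $W(ZK)$ for the It\^o integral of $s\mapsto Z(s)K(s)$; see \cite{dalang99,NQ07}. The inequalities of Burkholder and Minkowski give
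\begin{equation}
\label{BDG}
\|W(ZK)\|_p^2+\|ZK\|_p^2\leq C_p\int_0^T\cN_p(Z(s)K(s))^2ds,
\end{equation}
where $ZK$ is measured in the norm $(\int\|\cdot\|_0^2\,ds)^{1/2}$. The {\em solution} of \eqref{wave} is the unique predictable field with bounded second moments such that
$$u(z)=W(\sigma(u)G_z)+\int_0^t\int_{\bR^d}b(u(s,y))G_z(s,dy)ds.$$
It is $L^2(\Omega)$-continuous and stationary in $x$, and its moments of all orders are bounded \cite{dalang99}.

The next result is the maximum principle of \cite{BS17} (Lemma 4.1 there, rescaled as in the proof of Lemma 4.2).

\begin{lemma}
\label{lem-max}
For any $h>0$,
$$\sup_{\eta\in\bR^d}\int_{\bR^d}\frac{h^2}{1+h^2|\xi-\eta|^2}\mu(d\xi)=\int_{\bR^d}\frac{h^2}{1+h^2|\xi|^2}\mu(d\xi)=Ch^{2\alpha}.$$
\end{lemma}

\noindent {\bf Proof:} The function $h^2/(1+h^2|\xi|^2)$ is a mixture of Gaussian functions, so it is the Fourier transform of a function $g\geq 0$. The shifted integral equals $\int e^{i\eta\cdot y}g(y)f(y)dy$, which is largest at $\eta=0$. The last equality follows by scaling. $\Box$

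\vspace{3mm}

If $|z-z'|\leq h$, then $|\cF K_{z,z'}(s)(\xi)|\leq 2(h\wedge|\xi|^{-1})$. Hence
\begin{equation}
\label{K-bound}
|\cF K_{z,z'}(s)(\xi)|^2\leq\frac{Ch^2}{1+h^2|\xi|^2} \quad\mbox{and}\quad \|K_{z,z'}(s)\|_0\leq Ch^\alpha.
\end{equation}
We will also use an exact formula. For $w=(w_0,w')\in\bR\times\bR^d$, let
$$e_w(\xi)=e^{i(w_0|\xi|+w'\cdot\xi)}-1.$$
If $z=(t,0)$ and $r=t-s>h|w_0|$, then $\cF K_{z,z+hw}(s)=c_++c_-$, where
\begin{equation}
\label{def-c}
c_+(\xi)=\frac{e^{ir|\xi|}\,e_w(-h\xi)}{2i|\xi|},\qquad c_-(\xi)=-\frac{e^{-ir|\xi|}\,\overline{e_w(h\xi)}}{2i|\xi|}.
\end{equation}
For $w$ in a bounded set and any $r$, each of $c_+$ and $c_-$ obeys the first bound in \eqref{K-bound}.

\begin{lemma}
\label{lem-gauss}
There exist $c,\e_0>0$ such that, if $r=t-s>0$ and $0<h=|z-z'|\leq\e_0r$, then
$$\|\lambda G_z(s)+\lambda'h^{-\alpha}K_{z,z'}(s)\|_0^2\geq c\,(r^{2\alpha}\lambda^2+\lambda'^2)\quad\mbox{for all}\ \lambda,\lambda'\in\bR.$$
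\end{lemma}

\noindent {\bf Proof:} We may assume that $x=0$ and $z'=z+hw$ with $|w|=1$. Let $K=K_{z,z'}(s)$. By \eqref{def-c} and the change of variable $\zeta=h\xi$,
$$h^{-2\alpha}\|K\|_0^2=\int_{\bR^d}\Big|e^{ir|\zeta|/h}e_w(-\zeta)-e^{-ir|\zeta|/h}\overline{e_w(\zeta)}\Big|^2\frac{\mu(d\zeta)}{4|\zeta|^2}.$$
As $h/r\to0$, the cross term tends to $0$, by the Riemann--Lebesgue lemma in the radial variable. The convergence is uniform in $w$, because the functions $e_w(-\zeta)e_w(\zeta)|\zeta|^{-2}$ form a compact subset of $L^1(\mu)$. The remaining terms give $\frac12\int|e_w|^2|\zeta|^{-2}\mu(d\zeta)$, which is a positive continuous function of $w$. Thus $\|K\|_0\geq ch^\alpha$ when $h/r$ is small.

It remains to show that $K$ and $G_z(s)$ are almost orthogonal. We split the spectral integral at $|\xi|=R=(hr)^{-1/2}$ and apply the Cauchy--Schwarz inequality to each part:
$$|\langle K,G_z(s)\rangle_0|\leq C\big(hR^{\beta/2}r^\alpha+h^\alpha R^{-\alpha}\big)=Ch^\alpha r^\alpha\big((h/r)^{\beta/4}+(h/r)^{\alpha/2}\big).$$
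The conclusion follows. $\Box$

\section{Increments of the solution}
\label{sec-incr}

In this section, we bound the increments of $u$ and of its Malliavin derivatives with the exact exponent $\alpha$. Estimates with any smaller exponent are known \cite{DSS09,HHN14,DSS15}, but they would not give \eqref{main-bounds}. We begin with a commutator estimate. The coupling of $G_z$ and $G_{z'}$ by translation and dilation also appears in \cite{DSS09,HHN14}.

\begin{lemma}
\label{lem-comm}
Let $t\leq t'$, $|z-z'|\leq h$, $r'=(t'-s)_+$ and $K=K_{z,z'}(s)$. For a random field $Z$ on $\bR^d$ with values in a Hilbert space, let
$$M=\sup_{|y-x'|\leq r'+h}\|Z(y)\|_p,\qquad \omega=\sup_{|y-y'|\leq h}\|Z(y)-Z(y')\|_p.$$
Then
$$\cN_p(ZK)\leq C(h^\alpha M+r'^\alpha\omega)\quad\mbox{and}\quad\Big\|\int Z\,dK\Big\|_p\leq hM+2r'\omega.$$
\end{lemma}

\noindent {\bf Proof:} Let $r=(t-s)_+$, $Y=x+r\Theta$ and $Y'=x'+r'\Theta$. Then $|Y-Y'|\leq 2h$ and $0\leq r'-r\leq h\wedge r'$. For any function $g$,
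\begin{equation}
\label{coupling}
\int g\,dK=rE_\Theta[g(Y')-g(Y)]+(r'-r)E_\Theta[g(Y')].
\end{equation}
Taking $g=Z$ gives the second inequality.

For the first one, we compose $Z$ with the projection onto the ball $\{|y-x'|\leq r'+h\}$. This does not change $ZK$, and it does not increase $\omega$. We now have, for all $y,y'\in\bR^d$,
\begin{equation}
\label{Z-mod}
\|Z(y)\|_p\leq M,\qquad\|Z(y)-Z(y')\|_p\leq C\Big(1+\frac{|y-y'|\wedge r'}{h}\Big)\omega.
\end{equation}
Let $\psi_\ell(y)=\ell^{-d}(1-|y|/\ell)_+$ and $\phi_\ell(y)=\ell^{-d}1_{\{|y|\leq\ell\}}$. By scaling, $\int_0^\infty\ell^{d-\beta-1}\psi_\ell*\psi_\ell\,d\ell$ is a positive multiple of $f$. Therefore
\begin{equation}
\label{scales}
\|\nu\|_0^2=c\int_0^\infty\int_{\bR^d}|\psi_\ell*\nu(y)|^2\,\ell^{d-\beta-1}dy\,d\ell,
\end{equation}
and the same holds for $\phi_\ell$, with another constant. We write
$$\psi_\ell*(ZK)(y)=Z(y)\,\psi_\ell*K(y)+\int g\,dK,\qquad g(y')=\psi_\ell(y-y')\big(Z(y')-Z(y)\big).$$
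We claim that
$$\|g(Y')-g(Y)\|_p\leq C\omega\big(\phi_\ell(y-Y)+\phi_\ell(y-Y')\big).$$
If $\ell\leq h$, we bound $g(Y)$ and $g(Y')$ separately. Suppose that $\ell>h$. There is nothing to prove unless one of $Y,Y'$ is within distance $\ell$ of $y$, and by symmetry we may assume that $Y$ is. Then
$$g(Y')-g(Y)=\psi_\ell(y-Y')\big(Z(Y')-Z(Y)\big)+\big(\psi_\ell(y-Y')-\psi_\ell(y-Y)\big)\big(Z(Y)-Z(y)\big).$$
By \eqref{Z-mod}, its norm is at most $C\ell^{-d}\big(\omega+(h/\ell)(\ell/h)\omega\big)$. This proves the claim.

Relation \eqref{Z-mod} also gives $(r'-r)\|g(Y')\|_p\leq Cr'\omega\,\phi_\ell(y-Y')$. Hence, by \eqref{coupling},
$$\|\psi_\ell*(ZK)(y)\|_p\leq M|\psi_\ell*K(y)|+C\omega\,\phi_\ell*\big(G_z(s)+G_{z'}(s)\big)(y).$$
By \eqref{scales} and Minkowski's inequality in $L^{p/2}(\Omega)$,
$$\cN_p(ZK)\leq CM\|K\|_0+C\omega\|G_z(s)+G_{z'}(s)\|_0.$$
We conclude using \eqref{K-bound}. $\Box$

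\begin{theorem}
\label{th-incr}
For any $n\geq0$, $p\geq2$ and $z,z'\in[0,T]\times\bR^d$,
$$\|D^nu(z)-D^nu(z')\|_p\leq C_{n,p}|z-z'|^\alpha.$$
\end{theorem}

\noindent {\bf Proof:} We use induction on $n$, for all $p$ simultaneously. By Proposition \ref{prop-D}, it suffices to consider $|z-z'|\leq h\leq1$, and the function
$$\omega_n(s)=\sup_{|y-y'|\leq h}\|D^nu(s,y)-D^nu(s,y')\|_p$$
is bounded. For $n\geq1$, $D^n\sigma(u)$ is the sum of $\nabla\sigma(u)D^nu$ and of products which involve only lower derivatives of $u$. By H\"older's inequality and the induction hypothesis, its spatial increments over distance $h$ are bounded in $L^p(\Omega)$ by $C\omega_n(s)+Ch^\alpha$, and those of $D^{n-1}\sigma(u)$ by $Ch^\alpha$. The first bound also holds for $n=0$, and for $b$ in place of $\sigma$.

We subtract the equations \eqref{eq-D} at $z$ and $z'$, and apply \eqref{BDG} and Lemma \ref{lem-comm}. This gives
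$$\|D^nu(z)-D^nu(z')\|_p^2\leq Ch^{2\alpha}+C\int_0^{t\vee t'}\omega_n(s)^2ds.$$
Taking $t=t'$ and using Gronwall's lemma, we obtain $\omega_n\leq Ch^\alpha$. The general case follows from the same inequality. $\Box$

\vspace{3mm}

From now on, $u$ denotes the continuous modification of the solution.

\section{Densities of the solution}
\label{sec-dens}

In this section, we obtain an upper bound for the density of $(u(z),u(z'))$ and show that the density of $u(z)$ is positive. We fix $t_0\in(0,1)$ and assume that $t_0\leq t\leq t'\leq T$. All constants are uniform in $z$ and $z'$, as long as these points stay in a bounded set.

\subsection{The upper bound}

We first describe the Malliavin derivative on a short time window. Let $1_\delta$ be the operator of multiplication by $1_{[t-\delta,\infty)}(s)$ on $\cH$.

\begin{lemma}
\label{lem-window}
For any $\delta\in(0,t_0]$,
$$1_\delta Du(z)=1_\delta\,\sigma(u(z))G_z+R,\qquad\|R\|_p\leq C_p\,\delta^{2\alpha+1/2}.$$
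If in addition $h=|z-z'|\leq\delta$, then
$$1_\delta D\big(u(z')-u(z)\big)=1_\delta\,\sigma(u(z))K_{z,z'}+R',\qquad\|R'\|_p\leq C_p\,\delta^{\alpha+1/2}h^\alpha.$$
\end{lemma}

\noindent {\bf Proof:} We have $1_\delta Du(s,y)=0$ for $s\leq t-\delta$. By \eqref{eq-D}, \eqref{G-bound}, \eqref{BDG} and Gronwall's lemma,
\begin{equation}
\label{D-window}
\|1_\delta Du(s,y)\|_p\leq C\delta^{\alpha+1/2}\quad\mbox{for}\ s\leq t+\delta.
\end{equation}
By \eqref{eq-D}, both $R$ and $R'$ have the form
$$1_\delta\big(\sigma(u)-\sigma(u(z))\big)K+W\big(1_\delta D\sigma(u)\,K\big)+\iint1_\delta Db(u(s,y))K(s,dy)ds,$$
with $K=G_z$ and $K=K_{z,z'}$ respectively. Only times $s\in[t-\delta,t+\delta]$ contribute. Consider the three fields $\sigma(u)-\sigma(u(z))$, $1_\delta D\sigma(u)$ and $1_\delta Db(u)$ at these times. By Theorem \ref{th-incr} and \eqref{D-window}, their $L^p(\Omega)$-norms are at most $C\delta^\alpha$ for $|y-x|\leq4\delta$. By Theorem \ref{th-incr}, their increments over distance $h$ have norm at most $Ch^\alpha$. We apply \eqref{BDG}, together with \eqref{G-bound} for $R$ and Lemma \ref{lem-comm} for $R'$. $\Box$

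\vspace{3mm}

For a random vector $F$, let $\lambda(F)=\inf_{|v|=1}\|D(v\cdot F)\|_{\cH}$.

\begin{theorem}
\label{th-two}
Let $h=|z-z'|>0$ and $F=\big(u(z),h^{-\alpha}(u(z')-u(z))\big)$. For any $p\geq2$,
\begin{equation}
\label{nondeg}
\|1/\lambda(u(z))\|_p+\|1/\lambda(F)\|_p\leq C_p.
\end{equation}
Consequently, for any $n\geq1$, the density of $(u(z),u(z'))$ satisfies
\begin{equation}
\label{two-point}
p_{z,z'}(a,a')\leq C_n\,h^{-\alpha m}\Big(1+\frac{|a-a'|}{h^\alpha}\Big)^{-n}.
\end{equation}
\end{theorem}

\noindent {\bf Proof:} Let $\delta>0$ be small. We say that an inequality holds {\em with high probability} if, for every $p$, it fails with probability at most $C_p\delta^p$. By Lemma \ref{lem-window}, ellipticity and Markov's inequality, with high probability,
\begin{equation}
\label{one-point}
\|1_\delta D(v\cdot u(z))\|_{\cH}\geq c\,\delta^{\alpha+1/2}|v|\quad\mbox{for all}\ v\in\bR^m.
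\end{equation}
This proves the bound for $\lambda(u(z))$. For $\lambda(F)$, it suffices to show that $\lambda(F)\geq\delta^{13}$ with high probability. Since $h$ is bounded, $\lambda(F)\geq c\lambda'$, where $\lambda'=\lambda\big((u(z),u(z'))\big)$. There are three cases.

\vspace{2mm}

{\em Case 1. $h\leq\delta^2$.} We apply Lemma \ref{lem-gauss} to each component, for $s\in[t-\delta,t-\delta/2]$. By Lemma \ref{lem-window}, for all $v,v'\in\bR^m$,
$$\|D((v,v')\cdot F)\|_{\cH}\geq\big(c\,\delta^{\alpha+1/2}-|R|\big)|v|+\big(c\,\delta^{1/2}-h^{-\alpha}|R'|\big)|v'|.$$
In each bracket, the $L^p(\Omega)$-norm of the remainder is smaller than the main term by a factor $C_p\delta^\alpha$. Hence $\lambda(F)\geq c\,\delta^{\alpha+1/2}$ with high probability.

\vspace{2mm}

{\em Case 2. $h>\delta^2$ and $t'-t\leq\delta^3/2$.} We use the window $[t'-\delta^3,t']$. On this window, $G_z$ and $G_{z'}$ have squared norms of order $\delta^{9-3\beta}$. Their supports are at distance at least $\delta^2/4$, so their inner product is at most $C\delta^{9-2\beta}$. They are therefore almost orthogonal. We apply the first part of Lemma \ref{lem-window} at $z$ and at $z'$, with windows of length $\delta^3-(t'-t)$ and $\delta^3$. It follows that $\lambda'\geq c\,\delta^{3(\alpha+1/2)}$ with high probability.

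\vspace{2mm}

{\em Case 3. $t'-t>\delta^3/2$.} Let $q=\|D(v\cdot u(z)+v'\cdot u(z'))\|_{\cH}$. The derivative of $u(z)$ vanishes on the window $[t'-\delta^3/2,t']$. By \eqref{one-point} for $z'$ and this window, $|v'|\leq\delta^{-5}q$ for all $v,v'$, with high probability. With high probability we also have $|Du(z')|\leq\delta^{-1}$ and $\lambda(u(z))\geq\delta^5$. Then $\delta^5|v|\leq q+\delta^{-1}|v'|$, and hence $\lambda'\geq\delta^{12}$.

\vspace{2mm}

This proves \eqref{nondeg}. By Theorem \ref{th-incr}, all the Malliavin--Sobolev norms of $F$ are bounded. Proposition \ref{prop-dens} with $Y=(1+|F|^2)^n$ shows that the density of $F$ at $y$ is at most $C_n(1+|y|^2)^{-n}$. A linear change of variables gives \eqref{two-point}. $\Box$

\subsection{Positivity}

Positivity of the density for systems of this type was studied in \cite{EN13}. We include a direct proof which allows $\sigma$ to be unbounded. It uses a finite-dimensional shift of the noise, as in \cite{BP98}.

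\begin{theorem}
\label{th-pos}
The density $p_z(a)$ of $u(z)$ is positive and jointly continuous in $(z,a)$, for $t>0$.
\end{theorem}

\noindent {\bf Proof:} By \eqref{nondeg} and Proposition \ref{prop-dens}, the functions $p_z$ are bounded and Lipschitz, locally uniformly in $z$. Since $u(z)$ is continuous in law, $p$ is jointly continuous. We now fix $z$ and $a$.

\vspace{2mm}

{\em Step 1.} Let $\chi\in C_c^\infty(\bR^d)$ be equal to $1$ near $x$. Since $\int|\cF\chi|^2|\xi|^{d-\beta}d\xi<\infty$, there exists $k\in\cH_0$ such that $\langle\nu,k\rangle_0=\int\chi\,d\nu$. For small $\delta$, let $I_\delta=[t-\delta-\delta^2,t-\delta]$. For $v\in\bR^m$, let $k_v=\delta^{-3}1_{I_\delta}\,k\,v\in\cH$, and let $u^v$ be obtained from $u$ by shifting the noise by $k_v$. Then $u^v(z')$ satisfies the integral equation with the additional term
$$\delta^{-3}\int_{I_\delta}\int_{\bR^d}\chi(y)\sigma(u^v(s,y))v\;G_{z'}(s,dy)ds.$$
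The measure $\delta^{-3}1_{I_\delta}(s)G_{z'}(s,dy)ds$ has mass at most $2$ if $t'\leq t$, at most $\delta$ if $t'\in I_\delta$, and exactly $1+\delta/2$ if $z'=z$.

Fix $R>0$. By Gronwall's lemma, for $|v|,|v'|\leq R$ and $t'\leq t$, uniformly in $\delta$,
\begin{equation}
\label{lip-v}
\|u^v(z')\|_p\leq C,\qquad\|u^v(z')-u^{v'}(z')\|_p\leq C|v-v'|.
\end{equation}
We have $u^v=u$ before $I_\delta$. It follows that $\|u^v(z')-u(z')\|_p\leq C\delta$ for $t'\in I_\delta$. It also follows that the stochastic integral and the term in $b$ contribute $O(\delta^{1/2})$ to $u^v(z)-u(z)$. By Theorem \ref{th-incr}, the additional term at $z$ converges to $\sigma(u(z))v$. Hence
$$E_\delta(v):=u^v(z)-u(z)-\sigma(u(z))v\to0\quad\mbox{in}\ L^p(\Omega),\ \mbox{as}\ \delta\to0.$$
By \eqref{lip-v} and Kolmogorov's criterion, $\sup_{|v|\leq R}|E_\delta(v)|\to0$ in probability.

\vspace{2mm}

{\em Step 2.} We choose $R$, and then $\delta$, such that the event
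$$\Omega_0=\Big\{|u(z)-a|+2\leq\rho R,\ \sup_{|v|\leq R}|E_\delta(v)|\leq1\Big\}$$
has positive probability. On $\Omega_0$, if $|a'-a|\leq1$, the map $v\mapsto\sigma(u(z))^{-1}(a'-u(z)-E_\delta(v))$ sends the ball $\{|v|\leq R\}$ into itself. By Brouwer's theorem, $u^v(z)=a'$ for some $v$ in this ball.

Since $u(z)\in\bD^\infty$, the Sobolev embedding theorem shows that $v\mapsto u^v(z)$ is almost surely smooth. Let $L<\infty$ be its Lipschitz constant on the ball. On $\Omega_0$, for $\e\leq1$,
$$\Leb\{v:\ |v|\leq R,\ |u^v(z)-a|\leq\e\}\geq c\,\e^mL^{-m}.$$
By the Cameron--Martin formula, $P(|u(z)-a|\leq\e)=E[J_v1_{\{|u^v(z)-a|\leq\e\}}]$, where $J_v=\exp(-W(k_v)-\frac12\|k_v\|_{\cH}^2)$. Averaging over the ball, we obtain
$$\e^{-m}P(|u(z)-a|\leq\e)\geq c\,E\Big[1_{\Omega_0}L^{-m}\min_{|v|\leq R}J_v\Big]>0.$$
The right-hand side does not depend on $\e$, so $p_z(a)>0$. $\Box$

\section{Hitting probabilities}
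\label{sec-hit}

In this section, we prove \eqref{main-bounds}, together with its versions for fixed $t$ and for fixed $x$.

Let $I\subset(0,T)$ be a compact interval and $J\subset\bR^d$ a compact box, both with non-empty interior. In the rest of the article, $U$ is one of the sets
$$I\times J,\qquad\{t\}\times J\ \ (0<t<T),\qquad I\times\{x\}.$$
We denote its dimension by $N$, so that $N$ is $d+1$, $d$ or $1$, and we set
$$Q=N/\alpha.$$
Let $B$ be the cube $[-1,1]^N$ in the coordinate subspace parallel to $U$. For $z$ near $U$ and small $h$, we define the rescaled field
$$X_{z,h}(w)=h^{-\alpha}\big(u(z+hw)-u(z)\big).$$

We will need to control this field conditionally on $u(z)$.

\begin{lemma}
\label{lem-cond}
There exist finite measures $\Pi_a^{z,h}$ on $C(B;\bR^m)$, for $a\in\bR^m$, such that:\\
(i) the law of $(u(z),X_{z,h})$ is $da\,\Pi_a^{z,h}(dX)$;\\
(ii) $\int(1+\|X\|)^n\,\Pi_a^{z,h}(dX)\leq C_n$ for all $n,a,z,h$, where $\|\cdot\|$ is the H\"older norm of order $\alpha/2$;\\
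(iii) for any bounded Lipschitz function $\Phi$ on $C(B;\bR^m)$, the functions $a\mapsto\Pi_a^{z,h}(\Phi)$ form an equicontinuous family, indexed by $(z,h)$.
\end{lemma}

\noindent {\bf Proof:} We start with $p_z(a)$ times a regular conditional law, so that (i) holds. By Theorem \ref{th-incr}, the variables $|w-\tilde w|^{-2n\alpha}|X_{z,h}(w)-X_{z,h}(\tilde w)|^{2n}$ are bounded in every Malliavin--Sobolev norm. By \eqref{nondeg} and Proposition \ref{prop-dens}, for almost all $a$,
$$\int|X(w)-X(\tilde w)|^{2n}\,\Pi_a^{z,h}(dX)\leq C_n|w-\tilde w|^{2n\alpha}.$$
This holds for all rational $w,\tilde w$, and hence for all $w,\tilde w$. Since $X(0)=0$ and $p_z$ is bounded, Kolmogorov's criterion gives (ii) for almost all $a$.

Suppose that $\Phi$ is a smooth function of finitely many values of $X$, bounded together with its derivatives. By Proposition \ref{prop-dens}, $a\mapsto\Pi_a^{z,h}(\Phi)$ coincides almost everywhere with a Lipschitz function, whose Lipschitz constant does not depend on $(z,h)$. We apply this to a countable family of such functions which determines finite measures. Since (ii) implies tightness, we can modify $\Pi_a^{z,h}$ on a null set of values of $a$ so that it becomes weakly continuous in $a$. Then (ii) holds for all $a$, and (iii) holds for every $\Phi$ of this special form.

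Finally, on a H\"older ball, any bounded Lipschitz function is a uniform limit of uniformly bounded functions of the special form. Together with (ii), this gives (iii). $\Box$

\begin{theorem}
\label{th-hitting}
a) For any $R>0$, there exists $c>0$ such that, for any Borel set $A\subset[-R,R]^m$,
$$P\big(u(U)\cap A\neq\emptyset\big)\geq c\,{\rm Cap}_{m-Q}(A).$$
b) There exists $C>0$ such that, for any Borel set $A\subset\bR^m$,
$$P\big(u(U)\cap A\neq\emptyset\big)\leq C\,{\sf H}_{m-Q}(A).$$
\end{theorem}

\noindent {\bf Proof:} a) We use the second moment method, as in \cite{DSS10}. Let $\gamma=m-Q$. By \eqref{two-point} with $n$ large,
$$\int_U\int_Up_{z,z'}(a,a')dzdz'\leq C\int_0^Ch^{N-1-\alpha m}\Big(1+\frac{|a-a'|}{h^\alpha}\Big)^{-n}dh\leq C\kappa_\gamma(|a-a'|).$$
Let $\nu$ be a probability measure with compact support in $A$ and with finite energy $\mathcal{E}=\iint\kappa_\gamma(|a-a'|)\nu(da)\nu(da')$. For $\e\leq1$, let $\nu_\e$ be the convolution of $\nu$ with the uniform density on the ball of radius $\e$, and let $S_\e=\int_U\nu_\e(u(z))dz$.

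By Theorem \ref{th-pos}, $ES_\e\geq c$. Since $\gamma<m$, the average of $\kappa_\gamma(|\cdot|)$ over a ball is at most a constant times its value at the center. Hence $ES_\e^2\leq C\mathcal{E}$. By the Cauchy--Schwarz inequality, $P(S_\e>0)\geq c/\mathcal{E}$. On this event, the compact set $u(U)$ is within distance $\e$ of the support of $\nu$. We let $\e\to0$ and optimize over $\nu$.

\vspace{2mm}

b) We may assume that $m\geq Q$. If $u$ visits a set $A'$ at a point $z_0\in U$, then it visits $A'$ on $z+hB$ for every $z\in z_0+hB$. Therefore
\begin{equation}
\label{cover}
P\big(u(U)\cap A'\neq\emptyset\big)\leq(2h)^{-N}\int_{U+hB}P\big(u(z+hB)\cap A'\neq\emptyset\big)dz.
\end{equation}
Let $A'$ be the ball with center $a$ and radius $\e=h^\alpha$. By Lemma \ref{lem-cond},
\begin{equation}
\label{small-cube}
P\big(u(z+hB)\cap A'\neq\emptyset\big)\leq\int_{\bR^m}\Pi_{a'}^{z,h}\Big(1+\|X\|\geq\frac{|a-a'|}{h^\alpha}\Big)da'\leq Ch^{\alpha m}.
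\end{equation}
Thus $u(U)$ meets a given small ball of radius $\e$ with probability at most $C\e^{m-Q}$. We conclude by covering $A$ with small balls. $\Box$

\section{The tangent field}
\label{sec-tangent}

In this section, we find the limit of $X_{z,h}$ as $h\to0$, for a fixed $z=(t,x)$ with $t>0$. By stationarity, we take $x=0$ in the proofs.

Let $Z$ be an entry of $\sigma(u)$ or of $b(u)$. By Bochner's theorem, $E[Z(s,y)Z(s,y')]=\int e^{i\eta\cdot(y-y')}\pi_s(d\eta)$, where the measures $\pi_s$ have bounded total mass. For any finite complex measure $\nu$,
\begin{equation}
\label{bochner}
E\Big|\int Z(s,y)\nu(dy)\Big|^2=\int_{\bR^d}\Big|\int e^{i\eta\cdot y}\nu(dy)\Big|^2\pi_s(d\eta).
\end{equation}
We fix $w\in\bR^{1+d}$ and write $K_h=K_{z,z+hw}$. By \eqref{K-bound} and \eqref{bochner},
\begin{equation}
\label{fixed-freq}
\big\|\cF(Z(s)K_h(s))(\xi)\big\|_2\leq Ch\quad\mbox{for all}\ s,\xi.
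\end{equation}

The next lemma replaces local linearization. It says that the frequency $\xi$ of the noise only sees the values of $Z$ on the two light rays through $z$ with directions $\pm\xi/|\xi|$.

\begin{lemma}
\label{lem-rays}
Let $r=t-s$, $\theta=\xi/|\xi|$, and let $c_\pm$ be given by \eqref{def-c}. Define
$$L_h(s,\xi)=\big(c_+(\xi)Z(s,-r\theta)+c_-(\xi)Z(s,r\theta)\big)1_{\{s<t\}}.$$
Then
$$\lim_{h\to0}h^{-2\alpha}E\int_0^\infty\int_{\bR^d}\big|\cF(Z(s)K_h(s))(\xi)-L_h(s,\xi)\big|^2\mu(d\xi)ds=0.$$
\end{lemma}

\noindent {\bf Proof:} For fixed $(s,\xi)$, the difference is the integral of $Z(s)$ against a finite complex measure. By \eqref{bochner}, the quantity to be estimated equals $\iint\e_h(s,\eta)\pi_s(d\eta)ds$, where
$$\e_h(s,\eta)=h^{-2\alpha}\int_{\bR^d}\Big|\cF K_h(s)(\xi-\eta)-1_{\{s<t\}}\sum_\pm c_\pm(\xi)e^{\mp ir\eta\cdot\theta}\Big|^2\mu(d\xi).$$
By \eqref{K-bound} and the maximum principle (Lemma \ref{lem-max}), $\e_h(s,\eta)\leq C$ {\em uniformly in $\eta$}, $s$ and $h$. Moreover, $\e_h=0$ for $s>t+h|w_0|$. By dominated convergence, it suffices to prove that $\e_h(s,\eta)\to0$ for fixed $s<t$ and fixed $\eta$.

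For small $h$, we have $\cF K_h(s)=c_++c_-$. With $\zeta=h\xi$,
$$\e_h(s,\eta)\leq2\sum_\pm\int_{\bR^d}h^{-2}\big|c_\pm(\zeta/h-\eta)-c_\pm(\zeta/h)e^{\mp ir\eta\cdot\theta}\big|^2\mu(d\zeta).$$
For $\zeta\neq0$, we have $|\zeta/h-\eta|-|\zeta/h|\to-\eta\cdot\theta$, so the integrands tend to $0$ by \eqref{def-c}. When $h|\eta|\leq1$, they are bounded by $C(1+|\zeta|^2)^{-1}$, which is $\mu$-integrable. $\Box$

\vspace{3mm}

We now introduce the limit. Let $\Sigma$ be a finite measure on the unit sphere of $\bR^d$, with values in the non-negative symmetric $m\times m$ matrices. We denote by $|\Sigma|$ the total mass of its trace. Let $X^\Sigma$ be the centered $\bR^m$-valued Gaussian field on $\bR^{1+d}$ with covariance
\begin{equation}
\label{cov}
\Gamma^\Sigma(w,\tilde w)=c_\beta\int_{|\theta|=1}\int_0^\infty{\rm Re}\big[e_w(\varrho\theta)\overline{e_{\tilde w}(\varrho\theta)}\big]\varrho^{\beta-3}d\varrho\ \Sigma(d\theta).
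\end{equation}
This field has stationary increments and is self-similar of index $\alpha$. Since
\begin{equation}
\label{X-incr}
E|X^\Sigma(w)-X^\Sigma(\tilde w)|^2\leq C|\Sigma|\,|w-\tilde w|^{2\alpha},
\end{equation}
we may take it to be continuous. We write $d\theta$ for the surface measure on the sphere (the counting measure if $d=1$), and we define the random measure
$$\Sigma_z(d\theta)=\Big(\frac12\int_0^t(\sigma\sigma^T)\big(u(s,x+(t-s)\theta)\big)ds\Big)d\theta.$$

\begin{theorem}
\label{th-tangent}
Let $\Phi$ be a bounded continuous function on $C(B;\bR^m)$, and let $\Psi(\Sigma)=E\Phi(X^\Sigma)$. For any bounded random variable $Y$,
$$\lim_{h\to0}E[Y\Phi(X_{z,h})]=E[Y\Psi(\Sigma_z)].$$
\end{theorem}

\noindent {\bf Proof:} The fields $X_{z,h}$ are tight by Theorem \ref{th-incr}, so it suffices to consider finite-dimensional distributions. By \eqref{fixed-freq} with $\xi=0$, the term in $b$ contributes $O(h^{1-\alpha})$ to $X_{z,h}(w)$ in $L^2(\Omega)$. We may therefore replace $X_{z,h}(w)$ by the terminal value of the martingale $M_w^h$ with integrand $h^{-\alpha}\sigma(u)K_{z,z+hw}$.

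\vspace{2mm}

{\em Step 1. (The brackets.)} We show that $\langle M_w^h,M_{\tilde w}^h\rangle_\infty\to\Gamma^{\Sigma_z}(w,\tilde w)$ in $L^1(\Omega)$. We write the bracket in Fourier variables and replace each entry of the integrands by the corresponding $L_h$. This is allowed by Lemma \ref{lem-rays}, since $h^{-\alpha}L_h$ is bounded in $L^2(P\otimes ds\otimes\mu)$. We then set $\zeta=h\xi$.

The products of a term in $c_+$ with a term in $c_-$ are integrals of $e^{\pm2ir|\zeta|/h}$ against a function in $L^1(P\otimes ds\otimes\mu)$ which does not depend on $h$. They tend to $0$ in $L^1(\Omega)$, by the Riemann--Lebesgue lemma and dominated convergence. The other two products do not depend on $h$. After changing $\zeta$ to $-\zeta$ in the one which contains $c_+$, their sum is
$$\frac12\int_0^t\int_{\bR^d}{\rm Re}\big[e_w(\zeta)\overline{e_{\tilde w}(\zeta)}\big]\,(\sigma\sigma^T)(u(s,r\theta))\,\frac{\mu(d\zeta)}{|\zeta|^2}\,ds=\Gamma^{\Sigma_z}(w,\tilde w).$$

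{\em Step 2. (The joint law with $Y$.)} We follow the classical argument for stable convergence of martingales (see Chapter IX of \cite{JS03}). Let $M^h=\sum_jv_j\cdot M_{w_j}^h$ be a finite linear combination, with integrand $H^h$. By Step 1, $\langle M^h\rangle_\infty\to V=\sum_{j,k}v_j^T\Gamma^{\Sigma_z}(w_j,w_k)v_k$. We have to show that $E[Ye^{iM_\infty^h}]\to E[Ye^{-V/2}]$.

For any predictable $\psi\in L^2(\Omega;\cH)$,
\begin{equation}
\label{orth}
E\int_0^\infty|\langle H^h(s),\psi(s)\rangle_0|\,ds\to0.
\end{equation}
Indeed, if $\psi$ is the product of a bounded process and a fixed test function, then this expression is $O(h^{1-\alpha})$ by \eqref{fixed-freq}. The general case follows by density, since $H^h$ is bounded in $L^2(\Omega;\cH)$.

We may assume that $Y=0$ on $\{V>R\}$ for some $R$. Let $\mathcal{Z}^h$ be the martingale $\exp(iM^h+\frac12\langle M^h\rangle)$, stopped when the bracket reaches $R+1$. It is bounded uniformly in $h$. With $Y'=Ye^{-V/2}$, we have $E[Ye^{iM_\infty^h}]=E[Y'\mathcal{Z}_\infty^h]+o(1)$. By martingale representation, $Y'=EY'+W(\psi)$ for some predictable $\psi$. Hence
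$$|E[Y'\mathcal{Z}_\infty^h]-EY'|\leq C\,E\int_0^\infty|\langle H^h(s),\psi(s)\rangle_0|\,ds,$$
which tends to $0$ by \eqref{orth}. $\Box$

\section{Polarity of points}
\label{sec-polar}

In this section, we treat the critical dimension. We first show that the range of the tangent field has measure zero, uniformly in $\Sigma$. For $y\in\bR^m$ and $\e\in(0,1]$, let
$$\Phi_{y,\e}(X)=\Big(1-\frac{{\rm dist}(y,X(B))}{\e}\Big)_+,\qquad V_\e(\Sigma)=\int_{\bR^m}E\Phi_{y,\e}(X^\Sigma)\,dy.$$
Given $c_0,\Lambda>0$, let $\cS_\Lambda$ be the set of measures $\Sigma$ such that $\Sigma\geq c_0\,{\rm Id}\,d\theta$ and $|\Sigma|\leq\Lambda$.

The proof of the next lemma adapts L\'evy's argument that planar Brownian motion has zero area (see Section 2.2 of \cite{MP10}). The finite speed of propagation takes the place of independent increments.

\begin{lemma}
\label{lem-levy}
If $m=Q$, then $\sup_{\Sigma\in\cS_\Lambda}V_\e(\Sigma)\to0$ as $\e\to0$.
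\end{lemma}

\noindent {\bf Proof:} Let $\Sigma\in\cS_\Lambda$ and $X=X^\Sigma$. Let ${\bf e}$ be a coordinate vector parallel to $B$, chosen in a spatial direction unless $U=I\times\{x\}$. Let $B_j=B+8j{\bf e}$ for $j\geq0$.

\vspace{2mm}

{\em Step 1.} We show that $\Leb(X(B_0)\cap X(B_j))=0$ a.s. for $j\geq1$. For an odd integer $n$, the cube $nB$ is a union of $n^N$ translates of $B$. These include $B_0$ and $B_j$ if $n$ is large. By self-similarity and the relation $\alpha m=N$,
$$E\,\Leb(X(nB))=n^NE\,\Leb(X(B))<\infty.$$
By stationarity of the increments, the right-hand side is the sum of the expected measures of the images of the translates. Hence these images overlap in null sets.

\vspace{2mm}

{\em Step 2.} Fix $j\geq1$. We construct a continuous function $\varphi$, equal to $0$ on $B_0$ and to $1$ on $B_j$, of the form
\begin{equation}
\label{CM}
\varphi(w)={\rm Re}\int_{\bR^d}e_w(\xi)g(\xi)\frac{\mu(d\xi)}{|\xi|^2},\qquad\int_{\bR^d}|g(\xi)|^2\frac{\mu(d\xi)}{|\xi|^2}<\infty.
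\end{equation}
Suppose that ${\bf e}$ is spatial. Take a real $\chi\in C_c^\infty(\bR^d)$ which equals $0$ within distance $3$ of the origin, and $1$ within distance $3$ of $8j{\bf e}$. Let $\varphi$ solve the free wave equation with initial position $\chi$ and zero initial velocity. It has the required values, by the finite speed of propagation. Since $\chi(0)=0$, we have $\varphi(w)=(2\pi)^{-d}{\rm Re}\int e_w\,\cF\chi\,d\xi$, which is of the form \eqref{CM}.

If ${\bf e}$ is the time direction, take a real $\chi\in C_c^\infty(\bR)$ with the required values. Then $\chi(w_0)=\pi^{-1}{\rm Re}\int_0^\infty(e^{i\varrho w_0}-1)\cF\chi(\varrho)d\varrho$. In polar coordinates, this is \eqref{CM} on the time axis, with a radial function $g$.

\vspace{2mm}

{\em Step 3.} We show that $\Leb(X(B))=0$ a.s. By \eqref{CM}, the Cauchy--Schwarz inequality and the lower bound on $\Sigma$, the kernel $\Gamma^\Sigma(w,\tilde w)-c\,\varphi(w)\varphi(\tilde w){\rm Id}$ is non-negative definite for some $c>0$. Thus $X$ has the law of $X'+\varphi\,\Xi$, where $X'$ is a continuous Gaussian field and $\Xi$ is an independent non-degenerate Gaussian vector in $\bR^m$. By Step 1, almost surely,
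$$0=\int_{\bR^m}\Leb\big(X'(B_0)\cap(X'(B_j)+y)\big)dy=\Leb(X'(B_0))\,\Leb(X'(B_j)).$$
Adding $\varphi\,\Xi$ does not change either factor. Hence the events $\Omega_j=\{\Leb(X(B_j))>0\}$ satisfy $P(\Omega_0\cap\Omega_j)=0$ for all $j\geq1$. By stationarity of the increments, these events are pairwise disjoint up to null sets, and they all have the same probability. This probability must be $0$.

\vspace{2mm}

{\em Step 4.} By Step 3, $V_\e(\Sigma)$ decreases to $0$ for each $\Sigma\in\cS_\Lambda$. The set $\cS_\Lambda$ is weakly compact. By \eqref{cov} and \eqref{X-incr}, the law of $X^\Sigma$ on $C(B;\bR^m)$ depends continuously on $\Sigma\in\cS_\Lambda$, and the moments of its supremum are bounded. The functional $X\mapsto\int\Phi_{y,\e}(X)dy$ is continuous and has polynomial growth. Hence $V_\e$ is continuous on $\cS_\Lambda$, and we conclude by Dini's theorem. $\Box$

\vspace{3mm}

We can now answer the question raised in the introduction.

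\begin{theorem}
\label{th-polar}
Suppose that Hypothesis A holds. For any $a\in\bR^m$,
$$P\big(a\in u(U)\big)>0\quad\mbox{if and only if}\quad m<\frac{2N}{2-\beta}.$$
In particular, every point is polar for the solution of \eqref{wave} if $m(2-\beta)\geq2(d+1)$, and no point is polar if $m(2-\beta)<2(d+1)$.
\end{theorem}

\noindent {\bf Proof:} If $m\neq Q$, this follows from Theorem \ref{th-hitting}. Assume that $m=Q$, that is, $\alpha m=N$. By \eqref{cover}, \eqref{small-cube} and dominated convergence, it suffices to prove that, for each fixed $z$,
$$q(h):=h^{-\alpha m}P\big(a\in u(z+hB)\big)\to0\quad\mbox{as}\ h\to0.$$

{\em Step 1.} By Lemma \ref{lem-cond}.(i),
$$q(h)=\int_{\bR^m}\Pi_{a-h^\alpha y}^{z,h}\big(y\in X(B)\big)dy\leq\int_{\bR^m}\Pi_{a-h^\alpha y}^{z,h}(\Phi_{y,\e})\,dy.$$
By Lemma \ref{lem-cond}.(ii), the last integrand is at most $C(1+|y|)^{-m-1}$.

Fix $y$ and $\e$, and let $\Psi_{y,\e}(\Sigma)=E\Phi_{y,\e}(X^\Sigma)$. By Theorem \ref{th-tangent}, with $Y$ a function of $u(z)$, the measures $\Pi_{a'}^{z,h}(\Phi_{y,\e})da'$ converge weakly to the measure $E[\Psi_{y,\e}(\Sigma_z);u(z)\in da']$. Their densities are bounded and equicontinuous, by Lemma \ref{lem-cond}. Hence they converge locally uniformly to a continuous density $g_{y,\e}$ of the limit measure. It follows that
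$$\limsup_{h\to0}q(h)\leq\int_{\bR^m}g_{y,\e}(a)\,dy.$$

{\em Step 2.} Let $A_r$ be the ball with center $a$ and radius $r$. By the continuity of $g_{y,\e}$, Fatou's lemma and Fubini's theorem,
$$\int_{\bR^m}g_{y,\e}(a)\,dy\leq\liminf_{r\to0}\frac{E[V_\e(\Sigma_z);u(z)\in A_r]}{\Leb(A_r)}.$$
By ellipticity, $\Sigma_z\geq c_0\,{\rm Id}\,d\theta$ with $c_0=\rho^2t/2$. By \eqref{X-incr}, $V_\e(\Sigma)\leq C(1+|\Sigma|)^m$. Therefore, for any large $\Lambda$,
$$V_\e(\Sigma_z)\leq\sup_{\cS_\Lambda}V_\e+\frac{C}{\Lambda}(1+|\Sigma_z|)^{m+1}.$$
The variable $|\Sigma_z|$ is an integral of the variables ${\rm tr}(\sigma\sigma^T)(u(s,y))$, so it belongs to $\bD^\infty$. We apply Proposition \ref{prop-dens} to $F=u(z)$, with $Y=1$ and with $Y=(1+|\Sigma_z|)^{m+1}$. This gives
$$\limsup_{h\to0}q(h)\leq C\sup_{\cS_\Lambda}V_\e+\frac{C}{\Lambda},$$
where $C$ does not depend on $\e$ or $\Lambda$. We let $\e\to0$, using Lemma \ref{lem-levy}, and then $\Lambda\to\infty$. Hence $q(h)\to0$.

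The last assertion follows by covering $(0,\infty)\times\bR^d$ with countably many boxes. $\Box$

\appendix

\section{Results quoted from Malliavin calculus}

We denote by $D$ the Malliavin derivative with respect to $W$, by $\|\cdot\|_{n,p}$ the Malliavin--Sobolev norms, and by $\bD^\infty$ the space on which all these norms are finite. For the first result, see \cite{QS04,NQ07}, and \cite{EN13,DSS15} for systems.

\begin{proposition}
\label{prop-D}
Under Hypothesis A, the components of $u(z)$ belong to $\bD^\infty$, and $\|u(z)\|_{n,p}$ is bounded on $[0,T]\times\bR^d$ for all $n$ and $p$. The derivative $Du(t,x)$ vanishes after time $t$. Moreover,
\begin{equation}
\label{eq-D}
D^nu(z)=S_n\big(D^{n-1}\sigma(u)\,G_z\big)+W\big(D^n\sigma(u)\,G_z\big)+\int_0^t\int_{\bR^d}D^nb(u(s,y))G_z(s,dy)ds.
\end{equation}
Here $S_n$ is the sum over the $n$ positions in $\cH^{\otimes n}$ which the variable of $G_z$ can occupy, and the first term is absent if $n=0$.
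\end{proposition}

The second result follows from the integration by parts formula; see Propositions 2.1.4 and 2.1.5 of \cite{nualart06} and the accompanying estimates.

\begin{proposition}
\label{prop-dens}
Let $F$ be a random vector with components in $\bD^\infty$, such that $1/\lambda(F)$ has moments of all orders. Let $Y\in\bD^\infty$. Then the measure $E[Y;F\in da]$ has a bounded Lipschitz density. Its supremum and its Lipschitz constant are bounded in terms of finitely many of the norms $\|F\|_{n,p}$, $\|Y\|_{n,p}$ and $\|1/\lambda(F)\|_p$.
\end{proposition}

\end{document}
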